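\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\BB{\mathbb{B}}
\def\E{\mathcal{E}}
\def\L{\mathcal{L}}
\def\N{\mathcal{N}}
\def\R{\mathcal{R}}
\def\V{\mathcal{V}}
\def\eps{\epsilon}
\def\av#1{\langle #1\rangle}
\DeclareMathOperator{\Cp}{cap}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{Electrostatic capacity of polygons with many sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every large $N$, the regular $N$-gon is the only
minimizer of the electrostatic capacity among simple polygons, convex
or not, with given area and at most $N$ sides. This answers a question
of P\'olya and Szeg\H{o} for all but finitely many $N$. The same holds
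for each Riesz capacity of exponent $0<p<2$. The proof treats the
polygon as a discretization of the disc, using finite elements on the
circle.
\end{abstract}

\section{Introduction}

This paper concerns a question of P\'olya and Szeg\H{o} \cite{PS}: among
conducting plates in space shaped as $N$-gons of given area, does the
regular one have the least capacity?

We approach it from the continuous limit $N\to\infty$, in which the
minimizer is the disc. In starting from such a limit we follow the work of
Bambusi and Penati on lattice breathers \cite{BP}. They use finite
elements to place a discrete problem inside the energy space of its
continuous limit, in such a way that the gradient term is reproduced
exactly. The coercivity of the continuous minimizer is then inherited
by the discrete problem.

Our elements are as follows. Divide the circle into arcs $I_i$ and
consider the continuous functions $g$ which, on each arc, are linear
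combinations of $\cos\varphi$ and $\sin\varphi$. Such a function
describes a family of wedges $K_i$, one for each arc, in which
neighbouring walls lie on a common line. If $g$ has zero mean the
wedges cover the plane, and the area of their overlap is exactly
\[
\sum_i|K_i\cap B_R|-|B_R|=\frac12\int_0^{2\pi}(g'^2-g^2)\,d\varphi
\qquad(R\text{ large}).
\]
This form is coercive modulo translations, whatever the mesh. We choose
$g$ so that the walls pass through the vertices of the polygon. The
identity then controls the slow deformations, and what remains is a
problem in a single thin wedge.

There are two difficulties. First, the capacity is nonlocal, so the
wedges must carry the field above and outside the plate too. Second, a
nonconvex polygon can have folds, slits and spikes, and need not be
close to the disc in a norm in which the capacity is smooth. For this
reason the implicit function theorem of \cite{BP} is replaced here by
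a global inequality in each wedge.

P\'olya and Szeg\H{o} treated $N=3,4$ by Steiner symmetrization, for the
capacity and for several other quantities. For general $N$, Solynin
settled the conformal radius \cite{Sol}, and Solynin and Zalgaller the
logarithmic capacity \cite{SZ}. The Dirichlet eigenvalue was treated
for convex polygons with many sides in \cite{CGHL}. Very recently the
eigenvalue and the torsional rigidity were settled for all $N$ by Wang
\cite{Wang}, Li \cite{Li} and Bogosel, Bucur and Fragal\`a \cite{BBF};
see \cite{LX} for Neumann and Steklov eigenvalues. All these quantities
are defined by equations in the plane. For the electrostatic capacity,
and for the Riesz capacities (see \cite{Lau}), we know of no earlier
solution for any $N\ge5$.

The covering by overlapping triangles of prescribed proportions is an
idea of \cite{SZ}. A one-cell inequality combined with convexity in
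the opening angle is also the scheme of \cite{Wang,BBF}. The convexity
used in Lemma \ref{l.theta} is that of radial averaging \cite{BM}, the
remainder in Lemma \ref{l.rem} is a Weierstrass excess, and Lemma
\ref{l.trunc} is a variant of a standard truncation argument (compare
\cite{F2M3}).

Section \ref{main} states the result. Section \ref{fem} constructs the
finite elements, and Section \ref{appl} contains the estimates on the
capacity and the conclusion of the proof.

\section{Main result.}\label{main}

Fix $0<p<2$. For a compact set $E\subset\RR^2$ let
\[
C_p(E):=\Big(\min_\nu\iint|x-y|^{-p}\,d\nu(x)\,d\nu(y)\Big)^{-1},
\]
where $\nu$ ranges over the probability measures on $E$. Thus $C_1(E)$
is the electrostatic capacity of the plate $E\times\{0\}\subset\RR^3$.

\begin{definition}
A polygon is the compact set enclosed by a simple closed polygonal
line. We denote by $P_N$ a regular $N$-gon.
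\end{definition}

\begin{theorem}\label{t.main}
For every $p\in(0,2)$ there is $N_0(p)$ such that, if $N\ge N_0(p)$,
every polygon $P$ with at most $N$ sides satisfies
\[
\frac{C_p(P)}{|P|^{p/2}}\ \ge\ \frac{C_p(P_N)}{|P_N|^{p/2}} .
\]
Equality holds only if $P$ is a regular $N$-gon.
\end{theorem}

\subsection{Comments.}
\begin{enumerate}
\item We do not compute $N_0(p)$. The cases $5\le N<N_0(p)$ remain open.
\item Nothing is assumed on the angles, the side lengths or the
  convexity of $P$.
\item It follows that, at fixed area, $C_p(P_N)$ is strictly decreasing
  for large $N$.
\end{enumerate}

Below, $c$ and $C$ are positive constants that depend only on $p$,
unless otherwise stated.

\section{The finite elements.}\label{fem}

Let $e_\varphi=(\cos\varphi,\sin\varphi)$,
$n_\varphi=\partial_\varphi e_\varphi$ and $B_r=\{|x|\le r\}$. A mesh is
a division of $\TT=\RR/2\pi\mathbb Z$ into arcs $I_i$ of lengths
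$\alpha_i<\pi$. A continuous function $g$ is a \emph{finite element
function} if $g=O_i\cdot n_\varphi$ on $I_i$, for some points $O_i$. Its
wedges are
\[
K_i:=\{O_i+re_\varphi:\ r\ge0,\ \varphi\in I_i\}.
\]
We define the point $O$ by requiring $O\cdot n_\varphi$ to be the first
harmonic of $g$.

\begin{lemma}\label{l.overlap}
If $\int g=0$, then $\sigma:=\sum_i1_{K_i}-1$ is a.e.\ nonnegative and
vanishes a.e.\ for $|x|\ge C\|g'\|_\infty$. Moreover
\begin{equation}\label{e.overlap}
\int_{\RR^2}\sigma=\frac12\int_\TT(g'^2-g^2)\ge
\frac3{10}\sum_i\alpha_i|O_i-O|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell_x(\varphi)=x\cdot n_\varphi-g(\varphi)$. A point $x$ is
interior to $K_i$ exactly when $\ell_x$ passes from positive to negative
values inside $I_i$. Since $\ell_x$ has zero mean, it has at least one
such sign change, and exactly one if $|x|\ge C\|g'\|_\infty$.

For $R$ large, the ray $O_i+re_\varphi$ leaves $B_R$ at
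$r=\sqrt{R^2-g^2}+g'$. Integrating $r^2/2$ over $\TT$ gives the
identity, because the mixed term is a derivative. Finally,
$g_\perp=g-O\cdot n_\varphi$ contains only harmonics $|k|\ge2$, for which
$k^2-1\ge\frac35(k^2+1)$, and $g_\perp^2+g_\perp'^2=|O_i-O|^2$ on $I_i$.
\end{proof}

Fix a small $\delta>0$ and assume the following.
\begin{itemize}
\item[i.] $\Omega$ is compact, $B_{1-2\delta}\subset\Omega\subset
  B_{1+2\delta}$ and $|\Omega\triangle B_1|\le\eps$.
\item[ii.] $\V$ is a set of at most $N$ points in $\{||x|-1|\le\delta\}$,
  and each point of $\partial B_1$ is within $\eps$ of $\V$.
\item[iii.] $F$ is continuous for small $\alpha>0$, and
  $F(\alpha)/\alpha\to1$ as $\alpha\to0$.
\end{itemize}

\begin{theorem}\label{t.fem}
If $\eps$ is small enough, depending on $\delta$ and $F$, there is a
finite element function of zero mean, with at most $N$ arcs, such that
no point of $\V$ is interior to a wedge and, for some $r>0$,
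\[
|\Omega\cap K_i|=\tfrac12r^2F(\alpha_i),\qquad
\alpha_i\le C\eps,\qquad |O_i|\le C\delta,\qquad |r-1|+|O|\le C\delta^2 .
\]
\end{theorem}

\begin{proof}
Consider the compact convex subset of $C(\TT)$ formed by the functions
$g$ of zero mean and Lipschitz constant at most $6\delta$. For
$|x|\ge1/2$, the function $\ell_x$ has exactly one zero with $x\cdot
e_\varphi>0$. This zero is continuous in $g$ and uniformly Lipschitz in
$x$. Take as nodes the zeros corresponding to $x\in\V$. By ii,
$\alpha_i\le C\eps$.

Let $\Pi g$ be the finite element function equal to $g$ at the nodes,
and let $K_i$ be its wedges. Their apexes satisfy $|O_i|\le C\delta$. Put
\[
r_i=\big(2|\Omega\cap K_i|/F(\alpha_i)\big)^{1/2},\qquad
\gamma=r_i-1-(\Pi g)'\quad\text{on }I_i .
\]
The ray $O_i+re_\varphi$ meets $\partial B_R$ at $r=R+(\Pi g)'+O(\delta^2)$
when $R\ge1/2$. Hence i and iii give $|\gamma|\le3\delta$. Let
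$\bar\gamma$ be the mean of $\gamma$, and map $g$ to the primitive of
$\bar\gamma-\gamma$ with zero mean. This maps our set into itself. The
map is continuous, because $\gamma$ converges boundedly, off the
limiting nodes, when $g$ converges uniformly.

Let $g$ be a fixed point, given by Schauder's theorem. Integrating
$g'=\bar\gamma-\gamma$ over $I_i$ gives $r_i=1+\bar\gamma=:r$, and
therefore $g=\Pi g$. The points of $\V$ lie on walls, and the wedges do
not overlap on $\Omega\triangle B_1$. Comparing $\Omega\cap K_i$ with
$B_1\cap K_i$ we get $\int|\gamma|\le C\delta^2$ for $\eps$ small. This
bounds $|r-1|$ and $\int|g'|$, hence $|O|$.
\end{proof}

The absence of vertices will be used through the next lemma. We say
that $E$ is \emph{ruled} in an open convex set $Q$ if $\partial E\cap Q$
is a finite union of disjoint chords of $Q$, each having $E$ on exactly
one side. A polygon is ruled in any bounded $Q$ containing none of its
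vertices.

\begin{lemma}\label{l.window}
Let $E$ be ruled in $Q=\{|\eta|<t,\ |\xi|<w\}$, and let
\[
m=|Q\cap E\cap\{\xi>3w/4\}|+|(Q\setminus E)\cap\{\xi<-3w/4\}| .
\]
Then the length of the vertical sections of $E\cap Q$ differs, in
$L^1(d\eta)$, by at most $Cm$ from an affine function with values in
$[0,2w]$.
\end{lemma}

\begin{proof}
The components of $Q\setminus\partial E$ are convex. By a homothety of
ratio $1/8$, a convex subset of $Q$ touching the top has at least $1/64$
of its area in $\{\xi>3w/4\}$. Remove from $E$ its components touching
the top. The new set is ruled. Add to it the components of its
complement touching the bottom. We have modified an area at most
$Cm$. The surviving chords touch neither the top nor the bottom, so
they join the two vertical sides. The length of the sections is now
affine.
\end{proof}

\section{Application to the capacity}\label{appl}

\subsection{Capacity in a wedge}

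Put $s=1-p/2$. Let $K$ be the wedge $\{|\varphi|\le\alpha/2\}$ with
$\alpha\le\pi/2$, or the whole plane, in which case $\alpha=2\pi$. From
now on $B_r$ stands for $B_r\cap K$. Write $X=(x,z)$ and, for compact
$E\subset K$, define
\begin{gather*}
\E(U)=\frac{c_p}\alpha\int_{K\times\RR_+}z^{p-1}|\nabla U|^2,\qquad
a(E)=\frac{2|E|}\alpha,\qquad J(E)=\frac{\Cp E}{a(E)^{p/2}},\\
\Cp E=\inf\{\E(U):\ U\in C_c^\infty(\RR^3),\ U(\cdot,0)\ge1\text{ on }E\}.
\end{gather*}
We choose $c_p$ so that $\Cp B_r=r^p$. In the plane, $\Cp$ is a constant
multiple of $C_p$ \cite{CS}. The infimum is attained in the energy
space by a potential $U_E$, with $0\le U_E\le1$, which increases with
$E$. As usual, the capacity is strongly subadditive and
\begin{equation}\label{e.pyth}
\Cp E-\Cp E'=\E(U_E-U_{E'})\qquad\text{if }E'\subset E .
\end{equation}
We set $t=\tan(\alpha/2)$ and $T_\alpha=K\cap\{x_1\le1\}$. By symmetry
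$J(P_N)=J(T_{2\pi/N})$. Comparison with a sector gives $J(T_\alpha)\to1$
as $\alpha\to0$.

We use the following known facts.

\smallskip\noindent(A) In the plane, the trace Sobolev inequality
\[
\Big(\frac2\alpha\int_K|U(x,0)|^{4/p}dx\Big)^{p/2}\le C\E(U)
\]
holds, and $J\ge1$. Moreover, if $a(E)\to1$ and $J(E)\to1$, then
$a(E\triangle B_1)\to0$ up to translations \cite{COR}.

These statements hold in wedges, uniformly in $\alpha$ and with no
translation. Indeed, stretching the angle to $\pi/2$ preserves $a$ and
does not increase $\E$, and reflection then gives a centrally symmetric
set in the plane.

\smallskip\noindent(B) The potential of the unit disc is \cite{Lan}
\[
U_{B_1}(x,z)=\frac{\sin\pi s}{\pi^2}\int_{|y|<1}
\frac{(1-|y|^2)^{-s}}{(|x-y|^2+z^2)^{p/2}}\,dy .
\]
Its flux $-z^{p-1}\partial_zU_{B_1}$ on the disc is
$\gamma_p(1-|x|^2)^{-s}$, where $\gamma_p=2\sin(\pi s)/\pi$.

\smallskip\noindent(C) Nonnegative solutions of
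$\operatorname{div}(|z|^{p-1}\nabla v)=0$ satisfy the Harnack inequality
\cite{FKS}. The function $\Phi(y,z)=(y+\sqrt{y^2+z^2})^s$ is a solution
off the half-plane $\{y\le0,z=0\}$ of $\RR^3$. Every nonnegative solution
in the slit unit ball, even in $z$ and vanishing continuously on the
slit, is comparable with a multiple of $\Phi$ in the ball of radius
$3/4$. The constants depend only on $p$ \cite[Section 7]{CSS}.

\begin{lemma}\label{l.trunc}
For each $w\in(0,1/8)$ there is $\eps>0$, independent of $\alpha$, with
the following property. If $a(E\triangle B_1)\le\eps$ and $J(E)\le2$,
there are radii $r_\pm$ with $\pm(r_\pm-1)\in[w,2w]$ such that
$E'=(E\cap B_{r_+})\cup B_{r_-}$ satisfies
\[
J(E)\ge J(E')+c\,a(E\triangle E').
\]
The constant $c$ does not depend on $w$.
\end{lemma}

\begin{proof}
Let $m(r)=a(E\setminus B_r)$. By (C), $U_{E\cap B_r}\le U_{B_r}\le1-ch^s$
on $\{|x|\ge r+h,\ z=0\}$, for $h\le1$. So \eqref{e.pyth} and (A) give
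\[
\Cp E-\Cp(E\cap B_r)\ge ch^{2s}m(r+h)^{p/2}.
\]
Suppose the left side is $<10m(r)$ for all $r\in[1+w,1+2w]$. Then $m>0$
there and $m(r+h)\le(Ch^{-2s}m(r))^{2/p}$. For $\eps$ small, De Giorgi's
iteration, with steps $h=2^{-k}w$, gives $m(1+2w)=0$, a contradiction.
So for some $r_+$ the capacity drops by at least $10m(r_+)$, and $J$
drops by at least $cm(r_+)$. Replace $E$ with $E\cap B_{r_+}$.

Now let $m(r)=a(B_r\setminus E)$ and $v=U_{B_r}-U_{E\cap B_r}$. By strong
subadditivity, \eqref{e.pyth} and (B),
\[
\Cp(E\cup B_r)-\Cp E\le\E(v)\le
\frac C\alpha\int_{B_r\setminus E}(r-|x|)^{-s}v(x,0)\,dx .
\]
H\"older's inequality and (A) give, with $\nu=2s/(1+s)<1$,
\[
\E(v)^{1/(1+s)}\le\frac C\alpha\int_{B_r\setminus E}(r-|x|)^{-\nu}dx .
\]
Suppose $\E(v)>pm(r)/10$ for all $r\in[1-2w,1-w]$. Then $m>0$ there, and
averaging over radii in $[r,r+h]$ gives $m(r)\le Ch^{-2s}m(r+h)^{1+s}$.
The iteration gives $m(1-2w)=0$, again a contradiction. So for some
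$r_-$ the capacity grows by at most $pm(r_-)/10$, while the area grows
by $m(r_-)$. Hence $J$ drops by at least $cm(r_-)$.
\end{proof}

The next lemma says that the overlap of the wedges adds less energy
than its area would require.

\begin{lemma}\label{l.density}
In the plane, let $B_{1-2\delta}\subset\Omega\subset B_{1+2\delta}$ and
$D(x)=\frac{c_p}2\int_0^\infty z^{p-1}|\nabla U_\Omega|^2dz$, so that
$\Cp\Omega=\frac1\pi\int D$. As $\delta\to0$ and $x\to0$, we have
$D(x)\to p^2/4<p/2$, uniformly in $\Omega$.
\end{lemma}

\begin{proof}
Comparison with discs and interior estimates give $U_\Omega\to U_{B_1}$
in $C^1_{\rm loc}(z>0)$, and $|\nabla U_\Omega|\le
C\min(z^{2s-1},z^{-p-1})$ for $|x|\le1/4$. By dominated convergence it is
enough to consider $\Omega=B_1$ and $x=0$. By (B),
$-\partial_zU_{B_1}(0,z)=\gamma_pz^{1-p}/(1+z^2)$, whence
\[
\int_0^\infty z^{p-1}|\nabla U_{B_1}(0,z)|^2dz=\gamma_p\,p/2 .
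\]
The integral of $z^{p-1}|\nabla U_{B_1}|^2$ over the half-space equals
the total flux $2\pi\gamma_p/p$. Thus $c_p=p/\gamma_p$ and $D(0)=p^2/4$.
\end{proof}

\subsection{Coercivity on one element}

Let $\alpha$ be small, and let $T$ be either the sector $B_1$ or the
triangle $T_\alpha$. Its base consists of the points $x_\varphi=e_\varphi$,
respectively $x_\varphi=e_\varphi/\cos\varphi$, with $\varphi\in
I=[-\alpha/2,\alpha/2]$. We write $\av{\cdot}$ for the mean over $I$. For
$E\subset K$ put
\begin{gather*}
\Lambda_\varphi=\{\lambda>0:\lambda x_\varphi\in E\},\qquad
b=|\Lambda_\varphi|,\qquad j=|\Lambda_\varphi\triangle(0,b)|,\qquad
f_E=\int_{\Lambda_\varphi}d(\lambda^p),\\
G(E)=\big\langle j+\psi(b-\av b)\big\rangle,\qquad
\psi(y)=\frac{y^2}{\alpha+|y|}.
\end{gather*}
Thus $j$ measures the folds of $E$, and $b$ gives the position of its
edge relative to $T$.

\begin{proposition}\label{p.coerc}
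There is an even positive measure $\theta$ on $I$, of mass $\Cp T$ and
equal to $d\varphi/\alpha$ if $T=B_1$, such that
\begin{equation}\label{e.coerc}
\Cp E\ge\int f_E\,d\theta+cG(E)
\end{equation}
for every compact $E$ with $\frac34T\subset E\subset\frac32T$. Moreover,
for every Borel function $\zeta\ge0$,
\begin{equation}\label{e.theta}
\int\zeta\,d\theta\le C\av\zeta+\alpha^{101}\sup\zeta .
\end{equation}
\end{proposition}

We prove this in three lemmas. Put $V=1-U_T$ and $W=X\cdot\nabla V$.
Reflect evenly in $z$ and, repeatedly, across the walls. In a ball
$\BB_R$ of small fixed radius centred at $(x_\varphi,0)$, the reflected
plate is convex. Off the plate, $V$ and $W$ solve the equation in (C).
Comparison of $T$ with its dilates gives $W\ge0$, hence $W>0$ off the
plate.

\begin{lemma}\label{l.edge}
There are $z_0>0$ and $\kappa=C\alpha^s$ such that, for $\ell,z\le z_0$ and
$1\le\nu\le2$,
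\begin{align}
W\big((1+\nu z)x_\varphi,z\big)&\ge cz^{s-1},\label{e.W}\\
\sup_{\BB_\ell}V&\le C\ell^s\max(\ell,\alpha/2-|\varphi|)^{-\kappa}
\qquad\text{if }T=T_\alpha.\label{e.V}
\end{align}
\end{lemma}

\begin{proof}
Let $y$ be the coordinate along the outer normal to the base, with
$y=0$ at $x_\varphi$. In $\BB_R$ the plate contains $\{y\le-\sigma_R,z=0\}$,
where $\sigma_R=C(\alpha+R)R\le R/10$. Put $\Phi_R=\Phi(y+\sigma_R,z)$. By
(C) and the maximum principle, an even subsolution that vanishes on
this half-plane and is at most $1$ in $\BB_R$ is at most $CR^{-s}\Phi_R$
in $\BB_{R/2}$. Hence
\[
M_R:=\sup_{\BB_{R/2}}V/\Phi_R\le CR^{-s}\sup_{\BB_R}V .
\]
In $\BB_{R/2}$ we have $V-M_R\Phi_{R/2}\le CM_R\sigma_R^s$. The same bound,
applied to this difference, gives $M_{R/2}\le M_R(1+C(\alpha+R)^s)$.
Iterating, we obtain
\begin{equation}\label{e.decay}
\sup_{\BB_\ell}V\le C(\ell/R)^{s-\kappa}\sup_{\BB_R}V\qquad(\ell\le R).
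\end{equation}
If $T=T_\alpha$ and $\BB_R$ contains no corner, this holds with $\kappa=0$
by (C). Combining the two bounds proves \eqref{e.V}.

Put $v(d)=V((1+d)x_\varphi,0)$. The reflected plate lies in $\{y\le0\}$,
and $V\ge1-U_{B_{1/\cos(\alpha/2)}}$. So (C) and the maximum principle
give $v(d)\ge cd^s$. If $X\in\BB_d$, then $(1+4d)X$ is at distance at
least $d$ from the plate. Harnack's inequality gives $V(X)\le
V((1+4d)X)\le Cv(d)$. By \eqref{e.decay} there is then a fixed $\eps>0$
with $v(\eps d)\le v(d)/2$. Harnack's inequality for $W$ now yields
\[
cz^s\le v(z)-v(\eps z)\le Cz\,W\big((1+\nu z)x_\varphi,z\big).\qedhere
\]
\end{proof}

We call \emph{test function} a function $U=\min(1,\max(Q,0))$, where $Q$
is a polynomial on $\RR^3$ with $Q(0)>1$ and $Q\to-\infty$ at infinity. Let
$E$ be compact and contain the apex. There are test functions with
energy arbitrarily close to $\Cp E$, for which $\{U(\cdot,0)=1\}$ contains
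$E$ and lies in an arbitrarily small neighbourhood of $E$. To see this,
take a smooth competitor which is $>1$ on $E$ and $<1$ outside the
neighbourhood. Approximate it in $C^1$ by a polynomial on a large ball,
and subtract a small constant and a high even power of $|X|/R$, with
$R$ suitably large.

Use the coordinates $\tau=|X|^p$, $\omega=X/|X|$. For $0<u<1$ put
\[
\rho(u,\omega)=|\{\tau:U>u\}|,\qquad
\mathbf v=(p\rho,\nabla_\omega\rho),\qquad q=-\partial_u\rho,\qquad
\L(\rho)=\int\frac{|\mathbf v|^2}q\,d\mathfrak m,
\]
where $d\mathfrak m=\frac{c_p}{p\alpha}\omega_3^{p-1}d\omega\,du$. Let
$\tau_k(u,\omega)$ be the solutions of $U=u$ on the ray $\omega$. Let
$\eps_k=1$ if $U$ decreases at $\tau_k$, and $\eps_k=-1$ if it increases.
With $\mathbf v_k=\eps_k(p\tau_k,\nabla_\omega\tau_k)$ and
$q_k=|\partial_u\tau_k|$, a change of variables gives
\begin{equation}\label{e.lift}
\mathbf v=\sum_k\mathbf v_k,\qquad q=\sum_kq_k,\qquad
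\E(U)=\int\sum_k\frac{|\mathbf v_k|^2}{q_k}\,d\mathfrak m\ge\L(\rho).
\end{equation}
Let $\rho_*,\mathbf v_*,q_*$ be the same objects for $U_T$, so that
$\L(\rho_*)=\Cp T$.

All these functions $\rho$, and their positive linear combinations, are
continuous, piecewise analytic and strictly decreasing in $u$. Each of
them is therefore the radial function of a unique $U[\rho]$ which is
nonincreasing along rays, and $\E(U[\rho])=\L(\rho)$. The functional $\L$
is convex and homogeneous of degree one.

\begin{lemma}\label{l.theta}
For positive $f\in C(I)$ let $T[f]=\{\lambda x_\varphi:\lambda^p\le
f(\varphi)\}$ and $\N(f)=\Cp T[f]$. There is a measure $\theta$ as in
Proposition \ref{p.coerc}, satisfying \eqref{e.theta}, such that
$\N(f)\ge\int f\,d\theta$ for all such $f$.
\end{lemma}

\begin{proof}
If $T=B_1$, discard the derivative in $\varphi$ from $\E$. On each
meridian half-plane what remains is a competitor for a disc of radius
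$f^{1/p}$. So $\N(f)\ge\av f$.

Let $T=T_\alpha$. The functional $\N$ is increasing, homogeneous of degree
one and invariant under $\varphi\mapsto-\varphi$. If two test functions
equal $1$ on $T[f_1]$ and on $T[f_2]$, then $U[\rho_1+\rho_2]=1$ on
$T[f_1+f_2]$. So \eqref{e.lift} shows that $\N$ is subadditive. Take for
$\theta$ an even subgradient of $\N$ at $f=1$. It is a positive measure of
mass $\Cp T$, and $\N(f)\ge\int f\,d\theta$.

Let $I'$ be the part of $I$ within $\ell\le\alpha$ of $\varphi$. Take
$\zeta\in C(I)$ with $1_{I'}\le\zeta\le1$, supported within $2\ell$ of
$\varphi$. Let $\chi$ be a cutoff equal to $1$ on $T[1+\ell\zeta]\setminus
T$, supported in $\BB_{C\ell}$, with $|\nabla\chi|\le C/\ell$. Use
$U_T+\chi V$ as a competitor. Since $\chi V$ and $\chi^2V$ vanish on $T$,
they are orthogonal to $U_T$, and so
\[
\ell\,\theta(I')\le\E(\chi V)=\frac{c_p}\alpha\int z^{p-1}V^2|\nabla\chi|^2
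\le\frac C\alpha\ell^2\max(\ell,\alpha/2-|\varphi|)^{-2\kappa},
\]
by \eqref{e.V}. Thus $\theta$ has no atom at the endpoints, and
$d\theta\le C(\alpha/2-|\varphi|)^{-2\kappa}d\varphi/\alpha$. Since
$\kappa\log\alpha\to0$, the density is at most $C/\alpha$ at distance more
than $\alpha^{103}$ from the endpoints. The rest has mass at most
$\alpha^{101}$.
\end{proof}

\begin{lemma}\label{l.rem}
Let $U$ be a test function and $E=K\cap\{U(\cdot,0)=1\}$. If
$\frac34T\subset E\subset\frac74T$, then $\E(U)\ge\int f_E\,d\theta+cG(E)$.
\end{lemma}

\begin{proof}
Put $\Xi=\mathbf v_*/q_*$. The function $U[\rho_*+\eps\rho]$ equals $1$ on
$T[1+\eps f_E]$, and $f_E$ is continuous. Hence
$\L(\rho_*+\eps\rho)\ge\L(\rho_*)+\eps\int f_E\,d\theta$. Divide by $\eps$ and
let $\eps\downarrow0$. By monotone convergence,
$\int(2\Xi\cdot\mathbf v-|\Xi|^2q)\,d\mathfrak m\ge\int f_E\,d\theta$. By
\eqref{e.lift},
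\[
\E(U)\ge\int f_E\,d\theta+\R,\qquad
\R=\int\sum_k\frac{|\mathbf v_k-q_k\Xi|^2}{q_k}\,d\mathfrak m .
\]
It remains to show that $\R\ge cG(E)$.

Where $0<U<1$, define $\lambda(X)$ by $U(X)=U_T(X/\lambda)$, and put
$Y=X/\lambda$. In the original variables the integrand of $\R$ is
$z^{p-1}|\nabla U(X)-\lambda^{-1}\nabla U_T(Y)|^2
=z^{p-1}W(Y)^2|\nabla\log\lambda|^2$. Now take $Y$ as the variable, and
let $\lambda_k(Y)$ be the solutions of $U(\lambda Y)=U_T(Y)$. We get
\[
\R=\frac{c_p}\alpha\int Y_3^{p-1}W^2\sum_k
\frac{\lambda_k^{p-1}|\nabla\lambda_k|^2}{|\lambda_k+Y\cdot\nabla\lambda_k|}\,dY ,
\]
and $\lambda_k+Y\cdot\nabla\lambda_k$ has the sign of $\eps_k$.

Keep only the roots in $(1/2,2)$ and the points $Y=((1+\nu z)x_\varphi,z)$
with $1<\nu<2$, $0<z<z_0$. Put
\begin{gather*}
\Lambda(Y)=(0,\tfrac12]\cup\{\lambda\in(\tfrac12,2):U(\lambda Y)>U_T(Y)\},\\
\Gamma=\sum_k|\nabla\lambda_k|,\qquad
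\Sigma=\sum_k\frac{|\nabla\lambda_k|^2}{1+|\nabla\lambda_k|}.
\end{gather*}
Let $n(Y)$ count the roots with $\eps_k=-1$. At such roots
$|\nabla\lambda_k|\ge c$, and there are at most $2n+1$ roots in all.
Therefore
\begin{equation}\label{e.Gamma}
n\le C\Sigma,\qquad\Gamma\le C(\Sigma+\sqrt\Sigma).
\end{equation}
Where $n=0$, the set $\Lambda(Y)$ is an interval. It depends continuously
on $Y$ in measure, and $\Lambda(Y)\to\Lambda_\varphi$ as $z\to0$. Along almost
every coordinate line in $z$ or $\varphi$, the measure of the symmetric
difference of two such sets is at most $C$ times the integral of $\Gamma$
between the two points.

Since $dY\ge cz\,dz\,d\nu\,d\varphi$ and $p+2s=2$, the bound \eqref{e.W}
lets us fix $\nu$ so that
\[
\av R\le C\R,\qquad R(\varphi):=\int_0^{z_0}\Sigma\,dz .
\]
Fix $\varphi$, and let $z_1$ be the essential infimum of the heights at
which $n=0$, or $z_0$ if there are none. By \eqref{e.Gamma}, $z_1\le CR$.
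If $z_1=z_0$, then $j\le CR$ trivially. Otherwise $\Lambda(Y)$ is an
interval at height $z_1$, and
\[
j\le C\int_0^{z_1}\Gamma\,dz\le C(R+\sqrt{z_1R})\le CR .
\]
Next, for $z\le\alpha$, the length $|\Lambda(Y)|$ differs from $b(\varphi)$
by at most $C(R+\sqrt{\alpha R})$. Its oscillation in $\varphi$, averaged
over $0<z<\alpha$, is at most
\[
C\int_0^\alpha\av\Gamma\,dz\le C\big(\av R+\sqrt{\alpha\av R}\big).
\]
So there is a constant $b_0$ with $\psi(b-b_0)\le C(R+\av R)$. Since $\psi$
is even and convex, and $\psi(2y)\le4\psi(y)$, we may replace $b_0$ by
$\av b$ after averaging. Thus $G(E)\le C\R$.
\end{proof}

Proposition \ref{p.coerc} follows by approximating with test functions,
since the sections $\Lambda_\varphi$ converge in measure.

\subsection{Dependence on the angle}

\begin{proposition}\label{p.convex}
Let $F(\alpha)=\alpha J(T_\alpha)^{1/s}$ and $F(0)=0$. There is $c>0$ such
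that $F(\alpha)-c\alpha^4$ is continuous and convex for small $\alpha\ge0$.
\end{proposition}

\begin{proof}
Apply \eqref{e.coerc} with $T=B_1$ and $E=T_\alpha$. Here
$b=1/\cos\varphi$, $G\ge c\alpha^3$ and
$\av{b^p}=\av{b^2}^{p/2}+O(\alpha^4)$. Hence $J(T_\alpha)\ge1+c\alpha^3$. Set
$H(t^2)=(a(T_\alpha)/\Cp T_\alpha)^{1/s}$. Since $a(T_\alpha)=t/\arctan t$,
\begin{equation}\label{e.H}
F=\frac{2t}{H(t^2)},\qquad H(0^+)=1,\qquad H(t^2)\le1+\frac{t^2}3-ct^3 .
\end{equation}

Let $A_1,A_2,A_3$ be the integrals of $z^{p-1}(\partial_iU_{T_\alpha})^2$,
and let $A$ be their sum. Let $U'$ and $A'$ be the potential and the
corresponding sum for $t'=\lambda t$. For $\ell>0$ the function
$u=U'(x_1,\lambda x_2,\ell z)$ is a competitor for $T_\alpha$. By the
Cauchy--Schwarz inequality,
\[
A^2=\Big(\int z^{p-1}\nabla U_{T_\alpha}\cdot\nabla u\Big)^2
\le(A_1+\lambda^2A_2+\ell^2A_3)\,\lambda^{-1}\ell^{-p}A' .
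\]
Minimizing in $\ell$ bounds $\lambda/A'$ by a multiple, independent of
$\lambda$, of $(A_1+\lambda^2A_2)^s$. The bound is an equality for
$\lambda=1$. Since $H$ is a constant multiple of $(t/A)^{1/s}$, we obtain
\[
H(t'^2)\le H(t^2)\,\frac{1+kt'^2}{1+kt^2},\qquad k=\frac{A_2}{t^2A_1}.
\]
So $H$ is concave, hence continuous. Letting $t'\to0$ and using
\eqref{e.H} gives $k\le\frac13-ct$.

Thus $F$ is touched from below at $\alpha$ by a multiple, at least $1$, of
the function $\alpha'\mapsto t'/(1+kt'^2)$, where $t'=\tan(\alpha'/2)$. The
second derivative of this function at $\alpha$ is
\[
\frac{t(1+t^2)\,[1-3k(1+t^2)+k^2t^2]}{2(1+kt^2)^3}\ge c\alpha^2 .
\]
A continuous function touched from below at each point by a smooth
function with positive second derivative is convex. This applies to
$F-c\alpha^4$ for a small enough $c$.
\end{proof}

\subsection{Elements without vertices}

\begin{proposition}\label{p.cell}
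Given $w_0\in(0,1/4)$, there are $\alpha_*,c_0>0$ with the following
property. Let $\alpha\le\alpha_*$, and let $E\subset K$ be compact, with
$|E|=|T_\alpha|$, and ruled in the interior of $K\cap\{|x_1-1|<w_0\}$. Then
\[
J(E)\ge J(T_\alpha)+c_0\,a(E\triangle T_\alpha)^2-\alpha^{100}.
\]
If $E$ is a triangle cut from $K$ by a line, the last term can be
omitted.
\end{proposition}

\begin{proof}
Let $T=T_\alpha$. We shall fix a small $w_1\le w_0/10$ and a large integer
$n$. Put $w_k=8^{1-k}w_1$ for $1\le k\le n$. We may assume that
$\alpha\ll w_n$, that $J(E)\le2$, and that $a(E\triangle B_1)$ is as small
as we wish in terms of $w_n$. Indeed, otherwise (A) keeps $J(E)$ away
from $1$, while $J(T)\to1$, and the claim follows.

\emph{Choice of a scale.} Let $m$ be the $a$-measure of the part of
$E\triangle B_1$ where $||x|-1|>w_n/2$. The zones
$\{w_k/2<||x|-1|\le4w_k\}$ are disjoint, so one of them contains at most
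$m/n$ of this measure. For that $k$, apply Lemma \ref{l.trunc} with
$w=2w_k$. We get a set $E'$ with
\begin{equation}\label{e.gain}
J(E)\ge J(E')+cd,\qquad d=a(E\triangle E').
\end{equation}
From now on $b,j,G$ refer to $E'$. We have $|b-1|\le Cw_1$ and
$|\av b-1|\le w_n/8$. The part of $\Lambda_\varphi\triangle(0,1)$ where
$|\lambda-1|>w_n/3$ has length at most
$j+(|b-1|-w_n/3)_+\le j+2\psi(b-\av b)$. Consequently
\begin{equation}\label{e.m}
m\le d+CG,\qquad \av{|b-\av b|}^2\le Cw_1G .
\end{equation}

\emph{Comparison with a line.} The coordinates $\eta=x_2/x_1=\tan\varphi$,
$\xi=1/x_1$ map lines to lines. In the rectangle $|\eta|<t$, $|\xi-1|<w_k$,
the set $E'$ equals $E$ and is ruled. The part of $E'\triangle T$ where
$|\xi-1|>3w_k/4$ lies in the chosen zone. By Lemma \ref{l.window}, with
$\xi$ reversed, there is an affine function $A+B\eta$, with values in
$[1-w_k,1+w_k]$, such that
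\[
\Big\langle\Big|\,2-\int_{\Lambda_\varphi\cap(1/2,2)}\lambda^{-2}d\lambda
-(A+B\eta)\Big|\Big\rangle\le Cm/n .
\]
The set $\Lambda_\varphi\triangle(0,b)$ consists of two parts of equal
length, within $Cw_1$ of $1$. So replacing $\Lambda_\varphi$ with $(0,b)$ in
the integral of a fixed smooth function causes an error $O(w_1j)$. With
$b_1=1/(A+B\eta)$ and $\zeta=|b-b_1|+w_1j$, we obtain
\begin{gather*}
\av\zeta\le C(m/n+w_1G),\qquad f_{E'}=b_1^p+O(\zeta),\\
a(E')=\frac{a(T)}{A^2-B^2t^2}+O(\av\zeta).
\end{gather*}
Moreover $|B|t\le C\av{|b_1-\av b|}$, so that $B^2t^2\le C(w_1G+\av\zeta)$
by \eqref{e.m}.

\emph{Conclusion.} Since $\theta$ is even and $y\mapsto y^{-p}$ is convex,
$\int b_1^p\,d\theta\ge A^{-p}\Cp T$. Proposition \ref{p.coerc} now gives
\[
J(E')\ge J(T)+cG-C(m/n+w_1G)-\alpha^{100}.
\]
Here $c$ and $C$ do not depend on $w_1$ or $n$. Choose $w_1$ small and
$n$ large. By \eqref{e.gain} and \eqref{e.m},
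\[
J(E)\ge J(T)+c(d+G)-\alpha^{100}.
\]
Finally, $|a(E')-a(T)|\le d$ gives
$|\av b-1|\le C(d+\av j+\av{|b-\av b|})$. Hence
$a(E\triangle T)^2\le C(d+G)$, which proves the inequality.

If $E$ is a triangle, its closeness to $B_1$ forces its base to cross
the rectangle. Then $E'=E$, $j=0$ and we can take $b_1=b$. So $\zeta=0$,
and \eqref{e.theta}, the only source of the term $\alpha^{100}$, is not
needed.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}.}

Let $P$ have at most $N$ sides, $|P|=\pi$ and $J(P)\le J(P_N)$. We show
that $P$ is a regular $N$-gon if $N$ is large. Fix a small $\delta$ and
put $\mu=2\pi/N$. Constants may now depend on $\delta$, and $o(1)$ refers
to $N\to\infty$, uniformly in $P$.

\emph{The mesh.} By (A), after a translation $|P\triangle B_1|=o(1)$.
Lemma \ref{l.trunc} with $w=\delta$ gives a set $\Omega$ which equals $P$
in $\{||x|-1|<\delta\}$, satisfies assumption i with $\eps=o(1)$, and has
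$J(P)\ge J(\Omega)+c|P\triangle\Omega|$.

Consider a small square of side $\ell$ centred on $\partial B_1$, with two
sides parallel to the normal. If it contains no vertex of $P$, Lemma
\ref{l.window} gives $\ell^3\le C|P\triangle B_1|$. So the set $\V$ of the
vertices lying in $\{||x|-1|\le\delta\}$ satisfies ii with $\eps=o(1)$.
Apply Theorem \ref{t.fem} with the function $F$ of Proposition
\ref{p.convex}. If there are fewer than $N$ arcs, set the missing
$\alpha_i$ equal to zero.

\emph{The sum over the elements.} Regard $E_i=\Omega\cap K_i$ as a subset
of the wedge $K_i$, and put
\[
\omega_i=\frac{\alpha_i}{2\pi},\qquad J_i=J(T_{\alpha_i}),\qquad
S=\frac1{2\pi}\sum_iF(\alpha_i),\qquad \varpi=\frac1\pi\int\sigma .
\]
Then $a(E_i)=r^2J_i^{1/s}$. Use $U_\Omega$ as a competitor in each wedge.
By Lemmas \ref{l.overlap} and \ref{l.density}, with $\beta=(p/2+p^2/4)/2$,
\[
\sum_i\omega_i\Cp E_i\le\Cp\Omega+\beta\varpi,\qquad
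r^2S=\sum_i\omega_ia(E_i)=a(\Omega)+\varpi .
\]
For small $\delta$, the numbers $\Cp\Omega$ and $a(\Omega)$ are close to $1$
and $\varpi$ is small. Since $\beta<p/2$,
\begin{equation}\label{e.sum}
J(\Omega)-c\varpi\ge\frac{\sum_i\omega_i\Cp E_i}{(r^2S)^{p/2}}
=S^s+\sum_i\omega_i\Big(\frac{J_i^{1/s}}S\Big)^{p/2}\big(J(E_i)-J_i\big).
\end{equation}
Here $J_i^{1/s}/S=1+o(1)$. By Proposition \ref{p.convex} and
$\sum\alpha_i=N\mu$,
\[
S-J(P_N)^{1/s}\ge c\sum_{i=1}^N(\alpha_i^4-\mu^4)
\ge c\sum_{i=1}^N(\alpha_i^2-\mu^2)^2 .
\]

Call $K_i$ good if $|O_i|\le\delta/2$. In a good wedge, a rigid motion
and a dilation of ratio $1+O(\delta^2)$ turn $E_i$ into a set to which
Proposition \ref{p.cell} applies with $w_0=\delta/4$. Let $d_i$ be the
corresponding value of $a(E\triangle T_{\alpha_i})$. In the other wedges
$J(E_i)-J_i\ge1-J_i\ge-o(1)$. Since $|O|\le C\delta^2$, their total angle
is at most $C\varpi$ by \eqref{e.overlap}. Their contribution to
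\eqref{e.sum} is therefore absorbed by $c\varpi$. We conclude that
\begin{multline}\label{e.final}
|P\triangle\Omega|+\sum_i\alpha_i|O_i-O|^2+\sum_{\rm good}\alpha_id_i^2
+\sum_{i=1}^N(\alpha_i^2-\mu^2)^2\\
\le C\sum_i\alpha_i^{101}.
\end{multline}

\emph{The polygon is convex.} The terms with $\alpha_i>2\mu$ on the right
of \eqref{e.final} are absorbed by the last sum on the left. So the
left side is $O(N^{-100})$. It follows that there are exactly $N$ wedges,
that all are good, and that
\[
|\alpha_i-\mu|+|O_i-O|+d_i\le CN^{-49}.
\]
The function $F$ is Lipschitz near $0$ by Proposition \ref{p.convex}.
Hence $|P\triangle P'|\le N^{-40}$ for some regular $N$-gon $P'$ of
inradius close to $1$.

Centre a square of side $N^{-10}$ at a vertex of $P'$, with two sides
parallel to the axis of symmetry. The section lengths of $P'$ in this
square are at $L^1$ distance at least $cN^{-21}$ from every affine
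function. By Lemma \ref{l.window} the square contains a vertex of $P$.
This accounts for all the vertices of $P$, which are thus in strictly
convex position. A simple polygon with vertices in strictly convex
position is convex.

\emph{The polygon is regular.} Since $P$ is convex and
$|P\triangle B_1|=o(1)$, we have $\Omega=P$ and all the vertices belong to
$\V$. Each $E_i$ is then a triangle cut from $K_i$ by a line. By the
last statement of Proposition \ref{p.cell}, inequality \eqref{e.final}
holds with zero on the right. So $O_i=O$, $\alpha_i=\mu$ and $d_i=0$ for
every $i$. The $E_i$ are isosceles triangles with the same apex, angle
and area, and $P$ is a regular $N$-gon. \qed

\end{document}
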